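# Deterministic network decomposition from one potential function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghaffari and Grunau proved that a network decomposition with $O(\log n)$ colors and diameter $O(\log n)$ can be computed deterministically in $\tilde O(\log^2 n)$ LOCAL rounds. We give a short, self-contained proof. The algorithm is a single loop, analyzed with one potential function. A small modification runs in $O(\log^2 n)$ rounds, matching the classical randomized bound. The same tools give short proofs of their results on maximal independent sets and ruling sets.

## 1. Introduction

We work in the LOCAL model on an $n$-node graph $G=(V,E)$. Communication proceeds in synchronous rounds, and message size and local computation are unbounded. Nodes have distinct identifiers in $\{1,\dots,N\}$, where $N=n^{O(1)}$ is known to all and $N\ge4$. We write $d$ for distance in $G$ and $\log$ for $\log_2$.

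A *network decomposition* of diameter $D$ is a coloring of $V$ in which every connected component of every color class induces a subgraph of diameter at most $D$.

### Previous results

Network decompositions were introduced by Awerbuch, Goldberg, Luby and Plotkin [AGLP]. With randomness, $O(\log n)$ colors and diameter $O(\log n)$ can be achieved in $O(\log^2 n)$ rounds. Linial and Saks [LS] showed this for weak diameter, and Elkin and Neiman [EN] for the strong diameter used here.

Rozhoň and Ghaffari [RG] gave the first deterministic polylogarithmic algorithm. Ghaffari, Grunau, Haeupler, Ilchi and Rozhoň [GGHIR] reached $\tilde O(\log^3 n)$ rounds, with diameter $\tilde O(\log n)$. The main theorem of Ghaffari and Grunau [GG24, Theorem 1.1] gives $O(\log n)$ colors and diameter $O(\log n)$ in $\tilde O(\log^2 n)$ rounds.

The same paper computes a maximal independent set (MIS) in $\tilde O(\log^{5/3}n)$ rounds and an $O(\log\log n)$-ruling set in $\tilde O(\log n)$ rounds. To my knowledge, none of these three results has since been improved or given a simpler proof. For the status of MIS in 2026, see [KhS].

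### What is new

**Theorem 1.** *A network decomposition with $O(\log n)$ colors and diameter $O(\log n)$ can be computed deterministically in $O(\log^2 n)$ rounds.*

Sections 2–4 prove this with $O(\log^2 n\log\log n)$ rounds, using no outside result. **These three sections are the entire proof of [GG24, Theorem 1.1].** Section 5 removes the factor $\log\log n$.

The proof in [GG24] has three parts:

- a two-sided sampling theorem, built in three layers with recursive pipelining;
- a branching recursion over the bits of the head starts;
- a separate base case, with frontier reduction and cluster subsampling.

We replace all three by one inequality, Lemma 2.

Sections 6 and 7 use the same tools for the other two theorems of [GG24]. A *$\rho$-ruling set* is an independent set within distance $\rho$ of every node.

**Theorem 2.** *An MIS can be computed deterministically in $O(\log^{5/3}n)$ rounds.*

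By the standard reductions [Lu, Li], this bound also holds for maximal matching, $(\deg+1)$-list coloring and $(2\deg-1)$-list edge coloring.

**Theorem 3.** *An $O(\log\log n)$-ruling set can be computed deterministically in $O(\log n\,(\log\log n)^2)$ rounds.*

### The idea, and credit

Every node holds a probability distribution over nearby centers. If one center has more than two thirds of the mass, the node is ready to join that center's cluster. Otherwise, doubling the weights of a random half of the centers makes the distribution more concentrated: $\sum_v\mu(v)^\alpha$ drops by a constant factor in expectation. This drop is certified by a quadratic polynomial, so it is easy to derandomize. The weights are never reset, so each color costs only one doubling step.

Several ingredients are borrowed.

- Head starts, and clustering a node when one center clearly wins, come from [MPX, EN].
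- Raising head starts by derandomized coin flips comes from [GGHIR]. The aim of sharing this work between colors comes from [GG24].
- Ball growing is classical [AP, LS], and [GG24] also uses it to obtain strong diameter.
- Lemma 1 is the known combination of weighted defective coloring and conditional expectations [Li, Ku, KaS, GK, FGGKR]. We include a proof.
- That random reweighting concentrates a measure is familiar from stochastic localization [El].

The new ingredients are the potential of Lemma 2, its use across all colors at once, and the lazy relabeling of Section 5.

## 2. Choosing signs

A *quadratic* is a function of signs $\sigma\in\{-1,1\}^V$ of the form
$$Q(\sigma)=c+\sum_v \ell_v\sigma_v+\sum_{\{v,v'\}}w_{vv'}\sigma_v\sigma_{v'},$$
where the last sum is over pairs of distinct nodes. Its mean over uniformly random signs is $\mathbb EQ=c$. Call $|w_{vv'}|$ the *weight* of the pair $\{v,v'\}$, and let $\|Q\|$ be the total weight of all pairs.

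We call $Q$ *$r$-local* if $w_{vv'}=0$ whenever $d(v,v')>r$, and each node $v$ knows $\ell_v$ and all the $w_{vv'}$.

**Lemma 1.** *Let $Q$ be $r$-local and let $0<\varepsilon<1$. In $O(r(\log\log N+\varepsilon^{-2}))$ rounds one can find signs with $Q(\sigma)\le \mathbb EQ+\varepsilon\|Q\|$.*

*Proof.* The *defect* of a labeling of the nodes is the total weight of the pairs with equal labels. We first find a labeling with few labels and small defect.

*Shortening step.* Suppose there are $q^4$ labels, where $q$ is a power of two. Read the label of $v$ as a polynomial $f_v$ of degree at most 3 over $\mathbb F_q$. Node $v$ picks the $a\in\mathbb F_q$ that minimizes the weight of the pairs $\{v,v'\}$ with $f_{v'}\ne f_v$ and $f_{v'}(a)=f_v(a)$. Its new label is $(a,f_v(a))$, one of $q^2$ values.

Distinct polynomials agree in at most three points, so by averaging this minimum is at most $(3/q)\sum_{v'}|w_{vv'}|$. Say that a pair is *merged* if its labels were different and become equal. A merged pair is counted in the minimum at both of its ends. So the merged pairs have total weight at most $(3/q)\|Q\|$.

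Let $q_0$ be the least power of two with $q_0\ge6/\varepsilon$. Put $q_j=q_0^{2^j}$ and $L=\lceil\log\log N\rceil$. Labels of *level* $j$ take $q_j^2$ values. The identifiers serve as level $L$ and have defect zero. For $j=L-1,\dots,0$, shorten level $j+1$ to level $j$ using $q=q_j$. Level 0 then has $O(\varepsilon^{-2})$ labels and defect at most
$$\sum_j(3/q_j)\|Q\|\le(6/q_0)\|Q\|\le\varepsilon\|Q\|.$$

*Greedy step.* Go through the labels in order. When its label comes up, node $v$ picks $\sigma_v$ so that
$$\sigma_v\Big(\ell_v+\sum_{v'\text{ with an earlier label}}w_{vv'}\sigma_{v'}\Big)\le0.$$
Summing over $v$ shows that $Q(\sigma)$ is at most $c$ plus the defect.

Each shortening step, and each label in the greedy step, takes $O(r)$ rounds. ∎

## 3. The potential

Fix the constants $\alpha=1/216$, $\beta=\alpha\ln2$ and $\gamma=\alpha\beta$. They satisfy $\beta^2\le\gamma$ and $\beta/24=9\gamma$. For a probability distribution $\mu$ on $V$, define
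$$\phi(\mu)=\sum_v\mu(v)^\alpha .$$
Given signs $\sigma$, obtain $\mu^\sigma$ by doubling the mass of every $v$ with $\sigma_v=1$ and renormalizing. Since $\mu(v)\le\mu(v)^\alpha\le1$ and $\mu^\sigma\le2\mu$,
$$1\le\phi(\mu)\le N\qquad\text{and}\qquad\phi(\mu^\sigma)\le2^\alpha\phi(\mu).\tag{1}$$

**Lemma 2.** *Put $m=\sum_v\mu(v)\sigma_v$ and define the quadratic*
$$Q_\mu(\sigma)=\sum_v\mu(v)^\alpha\Big[1+\gamma+\tfrac\beta2(\sigma_v-m)-9\gamma(1-m^2)\Big].$$
*Then:*

- *(a) $\phi(\mu^\sigma)\le Q_\mu(\sigma)$ for all $\sigma$.*
- *(b) $\|Q_\mu\|\le9\gamma\,\phi(\mu)$.*
- *(c) If $\max_v\mu(v)\le2/3$, then $\mathbb EQ_\mu\le(1-2\gamma)\,\phi(\mu)$.*

*Proof.* (a) The mass that gets doubled is $y=(1+m)/2\in[0,1]$. Hence $\mu^\sigma(v)=2^{z_v}\mu(v)$, where
$$z_v=\frac{1+\sigma_v}2-\log(1+y)\in[-1,1].$$
On $[0,1]$ we have $\log(1+y)\ge y+y(1-y)/6$. Indeed, the difference vanishes at both endpoints, and its second derivative is at most $\frac13-\frac1{4\ln2}<0$. Therefore
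$$z_v\le\frac{\sigma_v-m}2-\frac{1-m^2}{24}.$$
Since $e^x\le1+x+x^2$ for $|x|\le1$, we get $2^{\alpha z_v}=e^{\beta z_v}\le1+\gamma+\beta z_v$. This is at most the bracket in the definition of $Q_\mu$. Multiply by $\mu(v)^\alpha$ and sum over $v$.

(b) The coefficient of $\sigma_v\sigma_{v'}$ is $18\gamma\,\phi(\mu)\mu(v)\mu(v')$, and $\sum_{\{v,v'\}}\mu(v)\mu(v')\le1/2$.

(c) We have $\mathbb E\sigma_v=\mathbb Em=0$ and $\mathbb Em^2=\sum_v\mu(v)^2\le2/3$. So each bracket has mean at most $1+\gamma-3\gamma$. ∎

## 4. The algorithm

Let $T=\lceil3\gamma^{-1}\ln N\rceil$. Every node $v$ has a *head start* $h(v)$, initially 0. Every node $u$ has a probability distribution $\mu_u$, supported on the nodes within distance $T+1$ of $u$ and given there by
$$\mu_u(v)\ \propto\ 2^{\,h(v)-d(u,v)}.$$
The *potential* of $u$ is $\phi(\mu_u)$. The potential of a set of nodes is the sum over its members. Colored nodes continue to act as centers and to relay messages.

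For $t=0,1,\dots,T-1$, do the following.

1. Call an uncolored node $u$ *ready* if $\mu_u(v)>2/3$ for some $v$, its *leader*. Call the other uncolored nodes *waiting*.
2. Give color $t$ to a set of ready nodes that holds at least half of their potential and whose components have diameter at most $4\log N$.
3. Apply Lemma 1 with $\varepsilon=1/9$ to $Q=\sum_{u\text{ waiting}}Q_{\mu_u}$. Increase $h(v)$ by one wherever $\sigma_v=1$.

**Adjacent ready nodes have the same leader.** If $v$ is the leader of $u$, then $\mu_u(v)\ge\mu_u(u)$, so $d(u,v)\le h(v)\le T$. Suppose that adjacent ready nodes $u,u'$ have leaders $v\ne v'$. Both leaders lie in both supports, and
$$4<\frac{\mu_u(v)}{\mu_u(v')}\cdot\frac{\mu_{u'}(v')}{\mu_{u'}(v)}
=2^{\,d(u,v')-d(u',v')+d(u',v)-d(u,v)}\le4,\tag{2}$$
a contradiction.

**Implementing step 2.** By the above, each connected component of the ready nodes lies within distance $T$ of a single leader. That leader collects the component in $O(T)$ rounds and processes it as follows.

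Pick a node of the component. Let $B_i$ be the ball of radius $i$ around it in the subgraph induced by what remains of the component. Take the least $i$ for which $B_{i+1}$ has at most twice the potential of $B_i$. By (1), every nonempty set has potential between 1 and $N^2$, so $i\le2\log N$. Color $B_i$, remove $B_{i+1}$ from the component, and repeat until nothing remains.

The colored balls are pairwise nonadjacent and have diameter at most $4\log N$. Together they hold at least half of the component's potential.

**Every node gets a color.** Step 3 replaces each $\mu_u$ by $\mu_u^\sigma$. Let $\Phi_{\rm ready}$ and $\Phi_{\rm wait}$ be the potentials of the ready and waiting nodes at the start of an iteration. At its end:

- the ready nodes that are still uncolored have potential at most $2^{\alpha-1}\Phi_{\rm ready}\le(1-2\gamma)\Phi_{\rm ready}$, by step 2 and (1);
- the waiting nodes have potential at most $Q(\sigma)\le\mathbb EQ+\|Q\|/9\le(1-\gamma)\Phi_{\rm wait}$, by Lemmas 1 and 2.

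So each iteration multiplies the potential of the uncolored nodes by at most $1-\gamma$. After $T$ iterations it is at most $N^2e^{-\gamma T}<1$. Every node has potential at least 1, so no node is uncolored.

**Rounds.** In $O(T)$ rounds, each node $u$ learns $\mu_u$ and sends it to the nodes in its support. This makes $Q$ a $(2T+2)$-local quadratic. An iteration therefore takes $O(T\log\log N)$ rounds.

We have obtained $T=O(\log n)$ colors and diameter at most $4\log N=O(\log n)$ in $O(\log^2n\log\log n)$ rounds. This proves [GG24, Theorem 1.1]. ∎

## 5. Removing the factor $\log\log n$

The extra factor comes only from the shortening steps. The pair weights grow slowly, so long labels rarely need to be recomputed.

At the start of iteration $t$, let $\Phi_t$ be the potential of the uncolored nodes, and put
$$P_t=(1-\gamma)^tN^2,\qquad
w^t_{vv'}=18\gamma\sum_{u\text{ uncolored}}\phi(\mu_u)\mu_u(v)\mu_u(v').$$
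The weights $w^t$ dominate those of $Q$, and their total is at most $9\gamma\Phi_t$. By (1) and $\mu^\sigma\le2\mu$, each of them grows by a factor of at most $4\cdot2^\alpha$ per iteration. Hence
$$w^{t+1}_{vv'}/P_{t+1}\le8\,w^t_{vv'}/P_t.\tag{3}$$

Modify step 3 as follows. Take $q_0=256$, and keep the labels of all levels between iterations. For $j=L-1,\dots,0$, recompute level $j$ from level $j+1$ **only if $2^j$ divides $t$**, using the weights $w^t$. Then run the greedy step for $Q$ on the level-0 labels.

There are now $\sum_{j<L}\lceil T/2^j\rceil=O(T)$ shortening steps in all. So the algorithm takes $O(T^2)$ rounds.

We show by induction that $\Phi_t\le P_t$. This holds for $t=0$; assume it up to $t$. Level $j$ was last recomputed in some iteration $s$ with $t-2^j<s\le t$, and level $j+1$ has not changed since. The pairs merged in that step had $w^s$-weight at most $(3/q_j)\cdot9\gamma P_s$. By (3), their $w^t$-weight is at most
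$$27\gamma P_t\cdot8^{2^j}/q_j=27\gamma P_t\cdot32^{-2^j}.$$
Every pair with equal level-0 labels is merged at some level. Summing over $j$, the defect is at most $\frac{27}{31}\gamma P_t$. So the greedy step gives $Q(\sigma)\le\mathbb EQ+\gamma P_t$. As in Section 4,
$$\Phi_{t+1}\le(1-2\gamma)\Phi_t+\gamma P_t\le P_{t+1}.$$
Since $P_T<1$, Theorem 1 follows. ∎

## 6. Maximal independent set

Ghaffari and Grunau [GG23] showed how to derandomize Luby's algorithm given a partition in which each neighborhood meets few clusters. Our loop computes such a partition faster, and this is the only new point in this section. We prove the remaining steps for completeness.

**Lemma 3.** *Let $1\le\lambda\le\log N$ be an integer. In $O(\log^2N/\lambda)$ rounds one can partition $V$ into clusters such that each cluster lies within distance $T/\lambda$ of a leader, and each neighborhood meets at most $K=16^\lambda T$ clusters.*

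*Proof.* Run the algorithm of Section 5 with $\mu_u(v)\propto2^{h(v)-\lambda d(u,v)}$ on the ball of radius $T/\lambda+2$. In step 2, color *all* ready nodes. Nodes with the same color and the same leader form a cluster.

The potential analysis is unchanged, so every node is clustered within $O(T^2/\lambda)$ rounds. The leader $v$ of $u$ satisfies $\lambda d(u,v)\le h(v)\le T$.

Fix an iteration, a neighborhood, and a ready node $u$ in that neighborhood, with leader $v$. Let $u'$ be another ready node there, with leader $v'\ne v$. As $d(u,u')\le2$, the product of ratios in (2) is now at most $16^\lambda$. Its second factor exceeds 2, so
$$\mu_u(v')>2\cdot16^{-\lambda}\mu_u(v)>16^{-\lambda}.$$
Also $\mu_u(v)>16^{-\lambda}$. So in each iteration the neighborhood meets at most $16^\lambda$ new clusters. ∎

We also need the sharper form of Lemma 1 from [GK, FGGKR]. The proof uses an idea of [BEG].

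**Lemma 4.** *Lemma 1 holds with $O(r(\log\log N+1/\varepsilon))$ rounds.*

*Proof.* Let $q=q_0$. Identify the $q^2$ level-0 labels with distinct nonconstant affine functions over $\mathbb F_{2q}$, and let $g_v$ be the function of $v$.

Go through all $a\in\mathbb F_{2q}$. At step $a$, an unfinished node $v$ proposes $g_v(a)$, and a finished node repeats its last proposal. Two nodes *collide* if they have different functions and the same proposal. Node $v$ finishes as soon as its current collisions have weight at most $\frac1q\sum_{v'}|w_{vv'}|$.

While $v$ is unfinished, it collides with any given $v'$ at most twice: at most once until $v'$ finishes, and at most once afterwards. There are $2q$ steps, so by averaging $v$ finishes.

Use the last proposals as new labels, and charge each merged pair to an end that finished last. The defect grows by at most $2\|Q\|/q\le\varepsilon\|Q\|$. The greedy step now has only $2q=O(1/\varepsilon)$ labels. Finally, replace $\varepsilon$ by $\varepsilon/2$. ∎

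**Proof of Theorem 2.** Apply Lemma 3 once, with $\lambda=\lceil\log^{1/3}N\rceil$. This takes $O(\log^{5/3}N)$ rounds.

Consider an induced subgraph with $M$ edges and no isolated nodes. We show how to find, in $O(\log^{2/3}N)$ rounds, an independent set whose removal together with its neighbors deletes $\Omega(M)$ edges. Repeating this $O(\log N)$ times gives an MIS, if isolated nodes are added to the output as they appear.

*Setup, as in [Lu, ABI].* Orient each edge toward the end with larger (degree, identifier). Put $p_u=1/\deg u$, and write $p(A)=\sum_{u\in A}p_u$. The out-neighborhoods satisfy $p(\mathrm{Out}(u))\le1$.

Call $v$ *good* if at least a third of its edges are incoming. For good $v$, let $\mathrm{In}(v)$ be a minimal set of in-neighbors with $p(\mathrm{In}(v))\ge1/3$. Minimality gives $p(\mathrm{In}(v))\le1$. Let $D=\sum_{v\text{ good}}\deg v$. Counting incoming edges gives $M\le D+(2M-D)/3$, so $D\ge M/2$.

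*Rounding inside clusters.* Let $J$ be the least integer with $2^J>108K^2\ln(4N)$, so $J=O(\lambda)$. The leader of each cluster $Y$ chooses multiples $p'_u\in[0,1]$ of $2^{-J}$, for the remaining nodes $u\in Y$, such that
$$|p'(A\cap Y)-p(A\cap Y)|\le\frac1{6K}$$
for each of the at most $2N$ sets $A$ of the form $\mathrm{In}(v)$ or $\mathrm{Out}(u)$.

Such values exist. Take the $2^Jp'_u$ independent and binomial with parameters $2^J$ and $p_u$. By the Chernoff bound, each condition fails with probability at most $2\exp(-2^J/(108K^2))<1/(2N)$. The leader finds suitable values by exhaustive search, so this step takes $O(T/\lambda)$ rounds.

Each set $A$ meets at most $K$ clusters, so $|p'(A)-p(A)|\le1/6$. Put $x=p'/8$ and define
$$F(x)=\sum_{v\text{ good}}\deg v\sum_{u\in\mathrm{In}(v)}x_u,$$
$$C(x)=\sum_{v\text{ good}}\deg v\sum_{u\in\mathrm{In}(v)}x_u\big[x(\mathrm{In}(v)\setminus\{u\})+x(\mathrm{Out}(u))\big].$$
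Then $F(x)\ge D/48$ and $C(x)\le F(x)/3$. Hence $F(x)-2C(x)\ge M/288$.

*Rounding the remaining bits, as in [FGGKR].* Let $\varepsilon=1/(2J+6)$. For $j=J+3,\dots,1$, the entries of $x$ are multiples of $2^{-j}$ in $[0,1]$. Let $x'_u=x_u+2^{-j}\sigma_u$ for the odd multiples, and $x'_u=x_u$ otherwise. Consider the 2-local quadratic
$$Q(\sigma)=(1+\varepsilon)^{j-1}C(x')-F(x').$$
Since $C$ has no square terms, $\mathbb EQ=(1+\varepsilon)^{j-1}C(x)-F(x)$. Since every changed entry was at least $2^{-j}$, we have $\|Q\|\le(1+\varepsilon)^{j-1}C(x)$. So Lemma 4 gives signs with
$$F(x')-(1+\varepsilon)^{j-1}C(x')\ge F(x)-(1+\varepsilon)^jC(x).$$
Replace $x$ by $x'$ and continue. All these steps together take $O(J(J+\log\log N))=O(\lambda^2)$ rounds. As $(1+\varepsilon)^{J+3}<2$, we end with a 0/1 vector satisfying $F(x)-C(x)\ge M/288$.

The set $I=\{u: x_u=1,\ x(\mathrm{Out}(u))=0\}$ is independent. The term $(v,u)$ of $F-C$ is positive only if $u\in I$ and $u$ is the only node of $\mathrm{In}(v)$ with value 1. In that case it equals $\deg v$. So the neighbors of $I$ have total degree at least $M/288$, and at least $M/576$ edges are deleted. ∎

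## 7. Ruling sets

We follow the degree reduction of [GG24], including its device of reweighting a node after each bad step. Its pipelined sampler is replaced by a threshold on head starts.

Let $H$ be an induced subgraph of maximum degree at most $\Delta$, where $\Delta_0\le\Delta\le N$ and $\Delta_0$ is a large constant. Put
$$k=\lfloor(\log\Delta)/20\rfloor\ge(\log\Delta)/40,\qquad \Delta'=2^{-k/20}\Delta\le\Delta^{1-1/800}.$$
Call a node *heavy* if its degree in $H$ exceeds $\Delta'$.

**Lemma 5.** *In $O(\log\Delta\log\log N)$ rounds one can find $S\subseteq V(H)$ such that all but a $\Delta^{-2}$ fraction of the heavy nodes have between 1 and $\Delta'$ neighbors in $S$.*

*Proof.* Start from $h=0$ and perform $k$ steps. Each step chooses signs and increases $h(v)$ by one wherever $\sigma_v=1$. At the end, output $S=\{v:h(v)\ge0.75k\}$.

For heavy $u$ and $b\in\{1,10\}$, define the following, with sums over the neighbors $v$ of $u$ in $H$:
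$$Z_{u,b}=\sum_v2^{bh(v)},\qquad m_{u,b}=\frac1{Z_{u,b}}\sum_v2^{bh(v)}\sigma_v.$$
A step is *bad* for $u$ if $m_{u,1}^2+m_{u,10}^2>1/25$.

Let $A=2^{2000}$ and $\varepsilon=1/(100A)$. Give $u$ the importance $W_u=A^i$, where $i$ is the number of its bad steps so far, and let $W=\sum_uW_u$. Choose the signs by applying Lemma 1 to the 2-local quadratic
$$Q=\sum_{u\text{ heavy}}W_u\,(m_{u,1}^2+m_{u,10}^2).$$

The coefficients of $m_{u,b}$ are nonnegative and sum to 1. Each is at most $2^{10k}/\Delta'\le\Delta^{-0.4}\le\varepsilon$, by the choice of $\Delta_0$. So $\mathbb EQ\le2\varepsilon W$ and $\|Q\|\le2W$, which gives $Q(\sigma)\le4\varepsilon W$.

The nodes for which the step is bad therefore have total importance at most $100\varepsilon W=W/A$. Thus $W$ at most doubles in each step. It follows that the fraction of heavy nodes with more than $k/20$ bad steps is at most $2^kA^{-k/20}=2^{-99k}\le\Delta^{-2}$.

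Consider any other heavy node $u$. A step multiplies $Z_{u,b}$ by $1+(2^b-1)y$, where $y=(1+m_{u,b})/2\in[0,1]$. Unless the step is bad, $y\in[0.4,0.6]$. The factor is then at least $2^8$ for $b=10$, and at most $1.6<2^{0.68}$ for $b=1$. So at the end,
$$Z_{u,10}\ge2^{7.6k}\deg u,\qquad Z_{u,1}\le2^{(0.68\cdot0.95+0.05)k}\Delta\le2^{0.7k}\Delta.$$
The first bound gives a neighbor with $h(v)\ge0.76k$, which lies in $S$. The second shows that at most $2^{-0.05k}\Delta=\Delta'$ neighbors lie in $S$. ∎

**Proof of Theorem 3.** Apply Lemma 5, and say that the exceptional heavy nodes *fail*. Discard from $S$ all nodes with more than $\Delta'$ neighbors in $S$; each of them is a failed node. Add the rest of $S$ to a set $X$, and delete these nodes and their neighbors from $H$.

A surviving heavy node has failed or is adjacent to a failed node. So the number of heavy nodes is multiplied by at most $(\Delta+1)/\Delta^2\le\Delta^{-1/2}$. After $O(\log N/\log\Delta)$ repetitions none is left, and we add all remaining nodes to $X$.

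Now every node of the original $H$ is in $X$ or adjacent to it. Nodes added at different times are nonadjacent, so $X$ induces maximum degree at most $\Delta'$. This stage takes $O(\log N\log\log N)$ rounds.

Start with $H=G$ and $\Delta=N$, and after each stage continue with $G[X]$ and $\Delta'$. After $O(\log\log N)$ stages the degree is below $\Delta_0$, and every node is within distance $O(\log\log N)$ of the remaining set. Output an MIS of that set, which takes $O(\log^*N)$ rounds in a graph of constant degree [Li]. ∎

If a degree bound $\Delta$ for $G$ is known, starting from it gives an $O(\log\log\Delta)$-ruling set, as in [GG24].
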